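\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb E}
\newcommand{\av}{\mathsf E}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbf R}
\newcommand{\A}{\mathbf A}
\newcommand{\B}{\mathbf B}
\newcommand{\cc}{\mathsf c}
\newcommand{\G}{\mathsf G}
\newcommand{\mm}{\mathsf M}
\newcommand{\tA}{\tilde{\mathcal A}}
\newcommand{\tB}{\tilde{\mathcal B}}
\newcommand{\K}{\mathcal K}
\newcommand{\J}{\mathcal J}

\title{Hyperbolic surfaces of every large genus\\ with no small eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

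\begin{abstract}
We prove that for every sufficiently large $g$, the modular surface has a smooth cover of genus $g$, with one cusp, whose Laplacian has no spectrum in $(0,\frac14)$. Filling in the cusp gives a closed hyperbolic surface of genus $g$ with $\lambda_1>\frac14$. This removes the $\epsilon$ from the spectral gaps $\frac14-\epsilon$ constructed by Hide and Magee.
\end{abstract}

\tableofcontents

\section{Introduction}

The Laplacian of the hyperbolic plane $\mathbb H$ has spectrum $[\frac14,\infty)$, and this limits the spectral gap of every large hyperbolic surface. A finite-area surface with cusps has essential spectrum $[\frac14,\infty)$. For closed surfaces, Huber \cite{Hub} showed that $\limsup\lambda_1\le\frac14$ as the genus grows.

Hide and Magee \cite{HM} proved that for each $\epsilon>0$, a uniformly random cover of large degree of a cusped surface has, with high probability, no new eigenvalue below $\frac14-\epsilon$. They deduced that there are large surfaces, both cusped and closed, whose spectral gaps tend to $\frac14$. It has remained unknown whether surfaces of arbitrarily large area can have spectral gap at least $\frac14$; see \cite{HP}. We show that they can.

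\begin{thm}\label{main}
For every sufficiently large $g$, the group $\mathrm{PSL}_2(\mathbb Z)$ has a torsion-free subgroup $\Gamma_g$ of index $12g-6$ such that $X_g=\Gamma_g\backslash\mathbb H$ has genus $g$, one cusp, and
\[
\operatorname{spec}(\Delta_{X_g})\cap[0,\tfrac14)=\{0\}.
\]
\end{thm}

\begin{cor}\label{closed}
For every sufficiently large $g$ there is a closed connected orientable hyperbolic surface of genus $g$ with $\lambda_1>\frac14$.
\end{cor}

Thus $\epsilon=0$ is attained by covers of the modular surface, and the limits in Corollaries 1.2 and 1.3 of \cite{HM} become exact bounds. Our covers are random, but they are deliberately not uniform. We prove nothing about uniformly random covers or about other base surfaces, so Theorem \ref{main} does not contain Theorem 1.1 of \cite{HM} as a special case.

\subsection{Prior work}

Selberg's conjecture would give gap $\frac14$ for congruence covers. The bound known there is $\frac{975}{4096}$ \cite{KS}. The theorem of \cite{HM} was given a rate by Hide \cite{Hide}, and extended to closed base surfaces by Magee, Puder and van Handel \cite{MPvH}. Anantharaman and Monk \cite{AM} obtained $\frac14-\epsilon$ for Weil--Petersson random surfaces. The best bounds we know for closed surfaces have the form $\frac14-O(g^{-c})$ and are due to Hide, Macera and Thomas \cite{HMT1,HMT2}. Shen and Wu \cite{SW} obtained a near optimal gap for the surfaces of Brooks and Makover \cite{BM}, which are built by gluing ideal triangles uniformly at random and filling in the cusps. We use the same pieces with a different gluing rule.

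For graphs the exact threshold is reached by interlacing families \cite{MSS,HPS} and by the edge universality theorem of Huang, McKenzie and Yau \cite{HMY}. A deterministic nonbipartite construction is announced in \cite{OAI}; we know only its statement. The direct analogue of \cite{MSS} for surfaces is false \cite{HP}.

Several of our tools have antecedents. Attaching half-planes to unglued sides imitates the tree extensions in \cite{HMY}. Controlling a resolvent through successive low-rank updates is the idea of \cite{BSS}. Following it along a flow on which it is nearly a martingale is the method of characteristics in random matrix theory, as in \cite{AH}. The operators $L$ and $J$ below come from Mayer's work on the Gauss map \cite{May}.

\subsection{Overview of proof}

We take ideal triangles with $n=12g-6$ sides in total, and glue the sides one pair at a time. At each moment we attach half-planes to the $m$ free sides and record the Green's function between those sides, at the energy $\frac14$ exactly. As in \cite{HM}, functions lifted from the base are discarded. The record is an $m\times m$ matrix $R$ with operator entries. One gluing replaces $R$ by a Schur complement, and it creates no eigenvalue below $\frac14$ if the $2\times2$ pivot is small (\S\ref{s2}).

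We write $R=C+S$, where $C$ describes propagation around the unfinished cusps. The remainder $S$ is analytic, which lets us work in dimension $n^{o(1)}$ (\S\ref{s3}). The gluing then has three stages.

In the \emph{critical stage} (\S\ref{s6}) pairs are chosen uniformly among those with a small pivot. The first four moments of $R$ stay under control until $m$ is slightly larger than $n^{2/3}$. At that time most of the Hilbert--Schmidt norm of $S$ is carried by a few large positive eigenvalues.

In the \emph{damping stage} (\S\ref{s7}) we bias the choice of pairs so as to shrink those eigenvalues. A bias acts with opposite signs on the even and odd parts of a boundary function. We can still damp both parts, because they lie in nearly orthogonal directions in $\mathbb R^m$. This orthogonality comes from a spectral gap for the Gauss map (\S\ref{s4}).

In the \emph{subcritical stage} (\S\ref{s8}) we return to uniform choices and show that $S$ decays. The last few sides are glued by hand so as to form a single cusp.

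\subsection{Notation}

Fix a sufficiently small absolute constant $\epsilon>0$ and put $N=n^\epsilon$. We write $A\lesssim B$ for $A\le n^{o(1)}B$. Constants $c>0$ may depend on $\epsilon$, but the exponents in $N^{O(1)}$ do not. A quantity is \emph{negligible} if it is smaller than every power of $n$, and $\approx$ means equality up to a negligible error. An event holds \emph{a.a.s.} if its probability tends to $1$. The Hilbert--Schmidt norm is $\|\cdot\|_2$. For a block matrix, $\Tr$ is the full trace, $\tr$ is the trace of a block, and $\langle Y\rangle=m^{-1}\sum_kY_{kk}$.

We write $\av$ for an average over independent uniform free sides, and $\E$ for the conditional expectation over one gluing. A prime denotes the value after that gluing. We say $Y\geq0$ has \emph{rate} $a$ and \emph{source} $s$ if $\E Y'\le(1+2a/m)Y+s$. Without a source, such a $Y$ grows at most like $m^{-a}$ in expectation.

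Each stage is stopped as soon as one of a list of quantities passes its threshold. All one-step estimates are made before this time. We bound the expectation of each stopped quantity, divided by its threshold, and conclude by Markov's inequality. For $Y$ in a Hilbert space we use that, if $\E Y'=PY+e$ with $P$ a contraction, then
\begin{equation}\label{hilb}
\E\|Y'\|^2\le(\|Y\|+\|e\|)^2+\E\|Y'-Y\|^2.
\end{equation}

\section{Gluing ideal triangles}\label{s2}

\subsection{Boundary values}

For $0\le\nu\le\frac12$ let $q_\nu(f)=\int|\nabla f|^2-(\frac14-\nu^2)f^2$, and let $K$ be the real space $L^2((0,\infty),d\eta)$. Move an oriented geodesic with a marked point to the upward imaginary axis, marked at $i$. We record the trace of $f$ on it by
\[
u(\eta)=\eta\int_0^\infty f(iy)\sqrt y\,\mathsf J_\nu(\eta y)\,dy\ \in K,
\]
where $\mathsf J_\nu$ is the Bessel function. The Hankel transform in $y$ turns $q_\nu$ into $\iint|\partial_x\hat f|^2+\eta^2|\hat f|^2$. So the least energy in a half-plane with trace $u$ is $\|u\|^2$. On the minimizer, moving a horizontal distance $1$ acts by $L=e^{-\eta}$.

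Reversing the orientation replaces $u$ by $Ju$, where $J=J_\nu$ is the self-adjoint involution with kernel $\mathsf J_{2\nu}(2\sqrt{\eta\eta'})$ \cite[6.516.1]{GR}. This kernel is bounded by $1$. Put $M=JLJ$.

The traces for $\nu$ and for $0$ are related by $u_\nu=D_\nu u_0$. Here $D_\nu$ is the Mellin multiplier $\gamma_\nu/\gamma_0$, with $\gamma_\nu(\xi)=\Gamma(\frac{\nu+3/2+i\xi}2)/\Gamma(\frac{\nu+1/2-i\xi}2)$. Since $\partial_\nu\log\gamma_\nu$ is bounded,
\begin{equation}\label{Dnu}
\|D_\nu^{\pm1}-1\|=O(\nu),\qquad\|J_\nu-J_0\|=O(\nu).
\end{equation}

Take $n/3$ oriented ideal triangles, with each side marked where it touches the incircle. Let $\omega$ be the permutation matrix with $\omega_{kl}=1$ if side $l$ follows side $k$ in its triangle. Put
\[
T=LJ\otimes\omega+JL\otimes\omega^*,\qquad
\mathcal E_R(u)=2\langle u,(1+R)^{-1}u\rangle\in[0,\infty]\quad(R\geq-1).
\]
Regard each triangle as lying in its own copy of $\mathbb H$. Placing two consecutive sides on the lines $x=1$ and $x=0$ shows that $\frac12(1+T)$ is the Green's operator of $q_\nu$ on the sides. Hence $1+T\geq0$, and
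\begin{equation}\label{energy}
\mathcal E_T(u)=\|u\|^2+\inf\{q_\nu(f):f\text{ is a function on the triangles with trace }u\}.
\end{equation}
Gluing side $i$ to side $j$, with the marked points matched, imposes $u_j=Ju_i$.

\subsection{Admissible gluings}

Let $R\geq-1$ be bounded and self-adjoint on $\mathcal H_1\oplus\mathcal H_2$, and let $\Sigma$ be a self-adjoint involution of $\mathcal H_1$. Call $\Sigma$ \emph{admissible} if, for some $a<1$, we have $\|u_1\|^2\le a\,\mathcal E_R(u)$ whenever $\Sigma u_1=u_1$. The infimum of $\mathcal E_R(u)-\|u_1\|^2$ over such $u_1$ then equals $\mathcal E_{R'}(u_2)$ for some $R'\geq-1$. By the definition, admissible gluings compose. Also, decreasing $R$ preserves admissibility and decreases $R'$.

\begin{lem}\label{schur}
If $\Sigma-\theta R_{11}$ is invertible for all $\theta\in[0,1]$, then $\Sigma$ is admissible and $R'=R_{22}+R_{21}(\Sigma-R_{11})^{-1}R_{12}$.
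\end{lem}

\begin{proof}
Let $G=1+\theta R\geq0$, and use subscripts $\pm$ for the eigenspaces of $\Sigma$. Then $\Sigma-\theta R_{11}=(1+\Sigma)-G_{11}$. An approximate null vector of $G_{--}$ is one of $G$, and hence of this operator. So $G_{--}$ is invertible. Imposing $u_-=0$ replaces $G$ by its Schur complement $\hat G$ with respect to $G_{--}$. The operator $2-\hat G_{++}$ is invertible for every $\theta$ and equals $1$ at $\theta=0$, so it is positive at $\theta=1$. This is admissibility. Eliminating $u_+$ gives the formula.
\end{proof}

\subsection{Partial surfaces}

Suppose that some sides have been matched and $m$ are free, and put $\tau=m/n$. We work in the space of zero-sum functions on the $n$ sides. It splits orthogonally as $\mathcal D\oplus\F$, where $\F$ consists of those supported on the free sides. All completions of the matching act on $\mathcal D$ by the same involution $\sigma$. Extend $\sigma$ by zero on $\F$, and put $\Sigma=J\otimes\sigma$.

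Starting from $T$, successive applications of Lemma \ref{schur} produce the compression $R=R^\nu$ of $(1-T\Sigma)^{-1}T$ to $K\otimes\F$. We view $R$ as an $m\times m$ block matrix with zero row sums.

Gluing $i$ to $j$ removes from $\F$ the projections of the basis vectors $\delta_i,\delta_j$. Their Gram matrix is $\G=1-\frac1m\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$. With $\iota=(\delta_i,\delta_j)$ and $\Sigma_2=\left(\begin{smallmatrix}0&J\\J&0\end{smallmatrix}\right)$ we get
\begin{equation}\label{step}
R'=Q(R+R\iota H\iota^*R)Q,\qquad H=(\G\Sigma_2-\iota^*R\iota)^{-1}.
\end{equation}
Here $Q$ is the projection onto $\F'$. As a form on $\F$ it equals $1-\iota\G^{-1}\iota^*$.

\begin{lem}\label{mono}
Among the values of $\nu$ for which the gluing is admissible, assumed to include $0$, the operator $G^\nu=D_\nu^{-1}(1+R^\nu)(D_\nu^*)^{-1}$ is decreasing in $\nu$, and $\|G^\nu\|=O(\nu^{-2})$.
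\end{lem}

\begin{proof}
By \eqref{energy}, $\mathcal E_{R^\nu}$ is an infimum of the sum of $q_\nu$ over the triangles and over half-planes attached along $\F$. For a fixed function this sum is affine and increasing in $\nu^2$, and it is nonnegative at $\nu=0$. So it is at least $4\nu^2$ times its value at $\nu=\frac12$. That value is at least the squared norm of the trace on $\F$.
\end{proof}

\section{Cusps}\label{s3}

\subsection{Chains}

A free side $k$ is joined to the next free side $k^+$ on the boundary by a \emph{chain} of $w_k$ corners around an ideal vertex. The previous side is $k^-$. Gluing $i$ to $j$ merges chain $i^-$ with chain $j$, and chain $j^-$ with chain $i$.

All our random steps will have $m\geq n^c$ and will be \emph{nearly uniform}. This means the following.
\begin{itemize}
\item Pairs at distance at most $3$ along the boundary are never chosen.
\item Each ordered pair has probability at most $(1+n^{-c})m^{-2}$.
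\item Each side is chosen with probability at least $(2-n^{-c})/m$.
\end{itemize}
So no cusp closes, $\sum_kw_k=n$, and every boundary component keeps at least three sides. Put $\Lambda=\exp(\log^{2/3}n)$ and $\phi(\eta)=\av e^{-\eta w}$.

\begin{lem}\label{chains}
A.a.s., at all times,
\begin{equation}\label{len}
\max_kw_k\le\Lambda/\tau,\qquad\phi(\eta)\le\Lambda^3\tau/\eta\quad(0<\eta\le1).
\end{equation}
These bounds imply $\av(1/w)\lesssim\tau$ and $w_{\min}\gtrsim n/m^2$.
\end{lem}

\begin{proof}
Let $W_p=\sum w_k^p$. Since $W_qW_{p-q}\le nW_{p-1}$, the expected increase of $W_p$ is $O(2^pnW_{p-1}/m^2)$. By induction $W_p$ has expectation at most $2^{O(p^2)}n\tau^{1-p}$. Take $p=\lceil\log^{1/2}n\rceil$ and dyadic $m$. As $W_p$ is increasing, this gives the first bound.

Fix a dyadic $\eta$, and consider times with $\tau\le\eta$. The first bound gives $1-\phi\geq1/(2\Lambda)$. A step destroys four chains and creates two, so
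\[
\E(\phi'-\phi)\le\tfrac2m(\phi^2-\phi+n^{-c}\phi),\qquad\E(\phi'-\phi)^2=O(\phi/m^2).
\]
Thus $\phi/(1-\phi)$ has rate $-1+n^{-c}$, which gives the second bound. The consequences follow from $\av(1/w)=\int_0^\infty\phi$ and $m\phi(1/w_{\min})\geq e^{-1}$.
\end{proof}

From now on \eqref{len} is one of the stopping conditions. Write
\[
T\Sigma=\A+\B,\qquad\A=L\otimes\omega\sigma,\qquad\B=M\otimes\omega^*\sigma.
\]
Let $C$ be the compression to $K\otimes\F$ of $(1-\A)^{-1}(LJ\otimes\omega)+(1-\B)^{-1}(JL\otimes\omega^*)$, and put $S=R-C$.

To compute $C$, let $\cc_0(\eta)$ be the weighted permutation matrix with entry $e^{-w_k\eta}$ at $(k,k^+)$. It results from eliminating the glued sides. Eliminating also the constant vector $\mathbf 1$ gives $C=\cc J+J\cc^*$, where $\cc(\eta)$ is the compression to $\F$ of $\cc_0+\cc_0\mathbf 1\mathbf 1^*\cc_0/(m(1-\phi))$. We have $\av(e^{-w\eta}-\phi)^2\le1-\phi$. By concavity and \eqref{len}, $1-e^{-w_k\eta}\le\Lambda(1-\phi)$. Hence
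\begin{equation}\label{cent}
\|\cc\|\le2,\qquad\cc_{kl}(\eta)=1_{l=k^+}e^{-w_k\eta}+O(\Lambda e^{-w_{\min}\eta}/m).
\end{equation}

Replacing $(K,L,J)$ by $(K\oplus K,\,L\oplus0,\,\text{swap})$ gives what we call the \emph{double} of the model. Its matrix is $\left(\begin{smallmatrix}0&\cc\\\cc^*&0\end{smallmatrix}\right)$, so $C$ is a fixed linear function of it.

\subsection{Tame vectors}

Let $r=\tau/(10\Lambda)$ and $\mathcal O=\{|\eta|<r\}\cup\{|\arg\eta|<\pi/4\}$. Call $v\in K$ \emph{tame} if $v=\eta^\nu h_1+J(\eta^\nu h_2)$, with $h_1,h_2$ holomorphic on $\mathcal O$ and bounded there by $n^{O(1)}e^{-\operatorname{Re}\eta/2}$. This applies coordinatewise in $K\otimes\mathbb R^n$. An operator is tame if it maps the unit ball to uniformly tame vectors.

\begin{lem}\label{tame}
The operators $LM$ and $ML$ are tame. The operators $L$, $M$, $(1-\A)^{-1}$, $(1-\B)^{-1}$ and their adjoints have norm $n^{O(1)}$ and preserve tameness. For tame $v$ and $0<\theta<\frac12$,
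\begin{equation}\label{nik}
\int_0^{\theta r}|v|^2\le(\log n)^{O(1)}\,\theta\,\|v\|^2+\text{negligible}.
\end{equation}
\end{lem}

\begin{proof}
We have $|\mathsf J_{2\nu}(2\sqrt{\eta\eta'})|=O(|\eta\eta'|^\nu e^{2b\sqrt{\eta'}})$, where $b=|\operatorname{Im}\sqrt\eta|$. In the sector, $b^2\le0.21\operatorname{Re}\eta$. So $J(\eta^\nu h_2)$, and $JLa$ for $\|a\|\le1$, are $\eta^\nu$ times entire functions bounded on $\mathcal O$ by $n^{O(1)}e^{0.45\operatorname{Re}\eta}$. Multiplication by $L$ restores the required decay.

It remains to bound $(1-e^{-\eta}\omega\sigma)^{-1}$ on $\mathcal O$. In the sector, away from the disc, we use $\|\omega\sigma\|\le1$. On $\mathbb R^n$, extend $\sigma$ by $\sigma\mathbf1=\mathbf1$. Then $\omega\sigma$ is a rank one perturbation of a matrix that is nilpotent of order $\max w_k$, and the denominator of its resolvent is $1-\phi(\eta)$. For $|\eta|\le2r$ we have $|1-\phi|\geq|\eta|/(2\tau)$. The only pole is therefore a simple one at $0$, with a residue of rank one, and it belongs to the constant vector. The maximum principle now gives the bound on zero-sum vectors.

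Finally, on $[0,r/2]$ a tame vector is negligibly close to $\eta^\nu$ times a polynomial of degree $\log^2n$. Nikolskii's inequality for that polynomial gives \eqref{nik}.
\end{proof}

\subsection{The finite model}

\begin{lem}\label{proj}
There is a projection $\Pi$ of rank $(\log n)^{O(1)}$, commuting with $J$, with the following properties. For tame $v$ we have $\Pi v\approx v$, even if $r$ is only $2n^{-2}$. Also $L_\Pi M_\Pi\approx LM$, where $L_\Pi=\Pi L\Pi$ and $M_\Pi=\Pi M\Pi$.
\end{lem}

\begin{proof}
Let $P$ be restriction to $[0,\log^2n]$, so that $L\approx LP$. Let $A_0$ be spanned by the eigenvectors of $PJP$ whose eigenvalues exceed $e^{-\log^2n}$ in modulus. The Taylor series of the kernel shows that $\dim A_0=O(\log^2n)$.

Cut $[0,\log^2n]$ into $[0,n^{-2}]$ and intervals of ratio at most $3/2$. Let $A$ be spanned by $A_0$ and by $\eta^\nu$ times the piecewise polynomials of degree $\log^2n$. Let $\Pi$ project onto $A+JA$. Taylor expansion gives the first property.

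Write $A=A_0\oplus A_1$ orthogonally. The space $A_0+JA_0$ is invariant under $P$ and $J$, and it is orthogonal to $A_1+JA_1$. On its complement $PJP\approx0$, and so $PJ\approx0$ on $A_1$. It follows that $P(1-\Pi)JP\approx0$. Hence $L\Pi M\approx LM$. This operator and its adjoint are tame, which gives the second property.
\end{proof}

The errors in the Taylor expansions are small pointwise. So a self-adjoint tame operator is negligibly close in $\|\cdot\|_2$ to its compression by $\Pi$.

The \emph{finite model} is obtained by replacing $(K,L,J)$ with $(\Pi K,L_\Pi,J)$. It still satisfies $1+T\geq0$ and \eqref{cent}. At one moment we shall add to $R^0$ a term $B\otimes1_\F$, with $B\geq0$ tame. This amounts to adding to $T$ a fixed tame operator $\mathbf V\geq0$. Until then $\mathbf V=0$. Adding $\mathbf V$ only increases $G^0$, so Lemma \ref{mono} remains true.

\begin{lem}\label{transfer}
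Suppose that $\|(1-(T+\mathbf V)\Sigma)^{-1}\|\le n^{O(1)}$ in the finite model. Then the same holds in the true model, the operator $S$ is tame, and the two versions of $S$ differ negligibly in $\|\cdot\|_2$.
\end{lem}

\begin{proof}
On tame vectors, $\A$ and $\B$ agree with their finite versions up to negligible errors. By Lemma \ref{tame}, so do $(1-\A)^{-1}$, $(1-\B)^{-1}$ and their adjoints. Now
\[
1-\A-\B-\mathbf V\Sigma=(1-\A)\bigl[1-(1-\A)^{-1}(\A\B+\mathbf V\Sigma)(1-\B)^{-1}\bigr](1-\B).
\]
The bracket is the same in both models up to a negligible error. This gives the first claim.

Let $C_A$ and $C_B$ be the two summands defining $C$, before compression. Then $S$ is the compression of the solution $X$ of
\[
(1-\A-\B-\mathbf V\Sigma)X=\B C_A+\A C_B+\mathbf V+\mathbf V\Sigma(C_A+C_B).
\]
The right side is tame, and is negligibly close in the two models. So $X=\A X+\B X+Y$ with $Y$ tame. Then $\A X=(1-\A)^{-1}(\A\B X+\A Y)$ is tame, and likewise $\B X$. Thus $X$ is tame. It therefore solves the finite equation up to a negligible error, and the resolvent bound finishes the proof.
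\end{proof}

\section{Second moments}\label{s4}

On Hilbert--Schmidt operators define $\mathcal A(X)=LXL$, $\mathcal B(X)=MXM$ and $\J(X)=JXJ$. Put $\M=\mathcal A+\mathcal B$ and $z=1-\tau$. We shall show that $X\mapsto J\langle RXR\rangle J$ stays close to
\[
\bar\M_\tau=\tau\M(1-z\M)^{-1},\qquad\bar\M_\tau(X)=\tau\sum_\gamma z^{|\gamma|-1}\gamma X\gamma^*.
\]
The sum is over nonempty words in $L$ and $M$. Note that $-\tau\partial_\tau\bar\M_\tau=\bar\M_\tau^2-\bar\M_\tau$.

\begin{lem}\label{contr}
For any finite direct sum of models and their doubles, true or finite, we have $0\le\M\le1$. Hence also $0\le\bar\M_\tau\le1$.
\end{lem}

\begin{proof}
Positivity is clear. Let $k_t=\eta^\nu e^{-t\eta}$, so that $Lk_t=k_{t+1}$ and $Jk_t=t^{-1-2\nu}k_{1/t}$. The operator $E=\int_0^\infty k_t\otimes k_t\,t^{2\nu}dt$ is bounded, positive and injective, and $JEJ=E$. The operators $LEL$ and $MEM$ are at most the integrals over $(1,\infty)$ and $(0,1)$ respectively. So $\M(E)\le E$. For a double, take $E=1$.

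If $X=E^{1/2}YE^{1/2}$ with $Y$ of finite rank, it follows that $\langle X,\M^kX\rangle$ is bounded in $k$. Such $X$ are dense, so $\M\le1$. For finite models, $\M$ is a compression of the true one.
\end{proof}

Let $\mathcal S$ be the part of $\bar\M_\tau$, in one finite model, that comes from words containing both letters.

\begin{lem}\label{gauss}
Let $n^{-1/2}\le\tau\le\frac12$. If $\nu\geq\tau$, then $\tr\mathcal S(1)\lesssim\tau/\nu$. If $\nu=0$, the trace of $\mathcal S$ on the eigenspace $\J=-1$ has modulus $\lesssim\tau$.
\end{lem}

\begin{proof}
We use Mayer's trace formula \cite{May}. In the true model, for integers $a_i\geq1$,
\[
\tr(L^{a_1}J\cdots L^{a_p}J)=\frac{\lambda^{-1-2\nu}}{1-(-1)^p\lambda^{-2}},
\]
where $\lambda$ is the larger eigenvalue of $\prod\left(\begin{smallmatrix}a_i&1\\1&0\end{smallmatrix}\right)$. In particular $\tr L^aJ\le1/a$ and $(\tr L^aM^b)^2\le1/(ab(ab+4))$. By Lemma \ref{proj}, $L_\Pi^aM_\Pi^b\approx L^aM^b$ for $a,b\le n$. So these two bounds hold in the finite model up to negligible errors, the first one for $a\geq2$. Exponents above $n$ contribute negligibly below.

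Put $\tA=\sum_{a\geq1}z^a\mathcal A^a$, $\tB=\J\tA\J$ and $\K=\tA^{1/2}\J\tA^{1/2}$. We have $1-z\M=(1-z\mathcal A)(1-\tA\tB)(1-z\mathcal B)$, and $\tA\tB$ has the same nonzero spectrum as $\K^2$. Lemma \ref{contr} and continuity in $z$ give $\|\K\|<1$. Group each word into runs of equal letters. This shows that, on the eigenspace $\J=\pm1$, the operator $\mathcal S$ is the compression of
\begin{equation}\label{runs}
\frac{2\tau}z\,\tA^{1/2}\Bigl(\pm\K+\frac{\K^2}{1\mp\K}\Bigr)\tA^{1/2}.
\end{equation}
Also $\tr\K^p=\sum z^{a_1+\dots+a_p}\bigl(\tr L^{a_1}J\cdots L^{a_p}J\bigr)^2\geq0$.

Let $\nu\geq\tau$. Since $\lambda$ grows exponentially with $p$, comparing traces with those at $\nu=0$ gives $\|\K\|\le1-c\nu$ in the true model. The $n^2$-th powers of $\tA\tB$ differ negligibly in the two models. So the bound also holds in the finite model, with a smaller $c$. Next,
\begin{align*}
\langle\tA1,\J\tA1\rangle&=\sum z^{a+b}\tr L^{2a}M^{2b}\lesssim1,\\
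\|\K\tA^{1/2}1\|_2^2&\le\sum z^{a+b+a'}\tr(L^{2a}M^b)\tr(M^bL^{2a'})\lesssim1.
\end{align*}
With \eqref{runs} this proves the first claim.

Let $\nu=0$. All traces of powers of $\K$ are nonnegative, so its spectral radius is an eigenvalue. Moreover
\[
\tr\K^2\le\sum_{a,b\geq1}\frac1{ab(ab+4)}+o(1)\le\zeta(2)^2-\tfrac45+o(1)<1.91.
\]
Hence every negative eigenvalue has square less than $0.96$, and $\|(1+\K)^{-1}\|=O(1)$. The trace of \eqref{runs} on $\J=-1$ is therefore $O(\tau)$ times $\tr\tA^2\J+\tr\K^2+\tr\tA\K^2$. This is $\lesssim\tau$ by the two trace bounds.
\end{proof}

\section{One random gluing}\label{s5}

\subsection{Set up}

We follow several values of $\nu$ at once, using the same gluings for all of them. At first they are $0$ and the powers of $2$ in $[1/n,1/2]$. Let $\nu_0$ be the largest power of $2$ below $n^{-0.15}$. From \S\ref{s7} on we drop the values in $(0,\nu_0)$.

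Let $\R$ be the direct sum of the matrices of the corresponding finite models and of their doubles. Its blocks have size $(\log n)^{O(1)}$. It obeys \eqref{step}, and $\R\geq-1$. Define $\M_m(X)=J\langle\R X\R\rangle J$.

Let $\Psi$ start as the identity and evolve by $\Psi'=Q(\Psi+\R\iota H\iota^*\Psi)$. By block inversion, each step adds $\Psi^*\iota H\iota^*\Psi$ to the inverse of $\Sigma-T-\mathbf V$ on the glued space. So polynomial bounds on $\Psi$ and $H$ give the hypothesis of Lemma \ref{transfer}.

Each stage has parameters $\Theta$, $x$ and $d_*$ satisfying
\[
n^c\le\Theta\le n^{0.34},\quad\Theta\le x\sqrt m\le x^2\Theta^2,\quad x\le n^{-c},\quad\Theta^{0.58}\le d_*\le\Theta^{0.6}.
\]
Define
\begin{gather*}
r_k=\|\R_{kk}\|+\tfrac1m,\qquad b_k=\|(\R^2)_{kk}\|,\qquad\rho_k=r_k+b_k/\Theta,\qquad d=\sum_k\|\R_{kk}\|_2^2,\\
e_{ij}=\|\R_{ij}\|+\rho_i\rho_j+(\rho_i+\rho_j)/\Theta+\tfrac1m.
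\end{gather*}
A pair is \emph{acceptable} if $e_{ij}\le\frac1{100}$ and its distance along the boundary is more than $3$. In this section the pair is uniform among acceptable ones. We assume that all earlier pairs were acceptable, and that:
\begin{itemize}
\item[(H1)] $\Tr\R^2\lesssim m$ and $\Tr\R^4\lesssim\Theta^4$;
\item[(H2)] $d\le d_*$, and $\|\Psi\|_2\le n^{20}$ at all times so far;
\item[(H3)] $\|\sum_k\R_{kk}\|\lesssim\Theta$;
\item[(H4)] $\av\rho^2\lesssim x/\sqrt m$.
\end{itemize}

Congruence by $\operatorname{diag}(t,1/t)$ fixes $\Sigma_2$ and can balance $r_i$ against $r_j$. So for an acceptable pair the Neumann series for $H$ converges, and
\begin{equation}\label{pivot}
H_{ij}=J+O(e_{ij}),\qquad H_{ii}=J\R_{jj}J+O(r_je_{ij}+1/m)=O(r_j).
\end{equation}
By Lemma \ref{transfer} and \eqref{cent}, the pivot of each true model differs from the finite one by $\lesssim1/m$. By Lemma \ref{schur}, an acceptable step is thus admissible in every model, true or finite.

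\begin{lem}\label{rows}
Under \textup{(H1)} and \textup{(H2)},
\begin{gather*}
b_k\lesssim\Theta^{0.56}+\Theta r_k,\qquad\max_k\rho_k\lesssim\Theta^{0.3},\qquad\av b^2\lesssim\Theta^{0.56}+\Theta^2d_*/m\le n^{-c}d_*,\\
\av\rho^2\lesssim\Theta^{-1.4},\qquad\max_i\av_je_{ij}^2\lesssim\Theta^{-0.7}.
\end{gather*}
With \textup{(H4)} also $\av e_{ij}^2\lesssim1/m$.
\end{lem}

\begin{proof}
Let $\nu<\nu'$ be consecutive values and $\Delta=G^\nu-G^{\nu'}$. By Lemma \ref{mono}, $\Delta\geq0$ and $\|\Delta\|\lesssim\min(\Theta,\nu^{-2})$. By \eqref{Dnu}, $\|\Delta_{kk}\|\lesssim\nu'+r_k$. Thus
\[
\|(\Delta^2)_{kk}\|\le\|\Delta\|\,\|\Delta_{kk}\|\lesssim\Theta^{0.56}+\Theta r_k.
\]
Since $G^{1/2}$ and $C$ are bounded, telescoping and Lemma \ref{transfer} give the first bound. Multiply it by $b_k$, average, and use $\av b\lesssim1$ and Cauchy--Schwarz to get the third. The remaining bounds follow from $r_k^2\lesssim d_*$, $\av r^2\lesssim d_*/m$ and $\av_j\|\R_{ij}\|^2\lesssim b_i/m$.
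\end{proof}

So a fraction $\lesssim1/m$ of all pairs is rejected, and a fraction $\lesssim\Theta^{-0.7}$ of the pairs containing any given side. In particular the step is nearly uniform.

\begin{lem}\label{meanH}
On zero-sum vectors, $\mathbf H=\E[\iota H\iota^*]$ has norm $\lesssim m^{-3/2}$.
\end{lem}

\begin{proof}
Set $H=0$ on rejected pairs. Then $H_{ij}-J=O(e_{ij})$, apart from $O(1)$ nearby pairs in each row. The constant matrix $J$ vanishes on zero-sum vectors, and the rest contributes $\lesssim m^{-3/2}$ by Cauchy--Schwarz. The diagonal blocks of $\mathbf H$ are $O(1/m)$ times $\av_jH_{ii}$. By \eqref{pivot}, (H3) and Lemma \ref{rows},
\[
\|\av_jH_{ii}\|\lesssim\Theta/m+(d_*/m)^{1/2}\Theta^{-0.35}\lesssim m^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Moments}

For block-size matrices $X_a$ of norm $\lesssim1$, put $\mm_k(X_1,\dots,X_k)=\Tr(\R X_1\cdots\R X_k)$.

\begin{lem}\label{mom}
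For $k\le4$ we have $\E(\mm_k'-\mm_k)^2\lesssim x^2\Theta^{2k}/m$. Up to errors $\lesssim x\Theta^k/m$,
\begin{align*}
\E(\mm_k'-\mm_k)&=\frac2m\sum_{a=1}^k\mm_k(\dots,\M_mX_a-X_a,\dots)&&(k=1,3),\\
\E\bigl((m-2)\M_m'-m\M_m\bigr)&=2\M_m^2-4\M_m&&(k=2).
\end{align*}
For $k=4$ the first formula holds with an additional error $\lesssim(\|\mm_3\|/m)^2$.
\end{lem}

\begin{proof}
Expand $\mm_k'$ using \eqref{step}. Each term other than $\mm_k$ is a cyclic product of blocks $\R^{(p)}_{ab}$ with $a,b\in\{i,j\}$. Here $\R^{(p)}$ denotes a product of $p$ factors $\R$ separated by weights $X_a$. Consecutive blocks are joined by an entry of $H$ or of $-\G^{-1}$.

Regard $H_{ii}$ as a block with $p=1$ and indices $jj$, placed between two joints $J$; and likewise $H_{jj}$. Every joint now exchanges $i$ and $j$, except for the diagonal entries of $\G^{-1}$. Suppose there are $s$ entries of $\G^{-1}$. Then $\sum(p-1)=k-s$, and the numbers of $ii$ blocks and $jj$ blocks differ by at most $s$.

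After division by $\Theta^{p-1}$, a diagonal block is $\lesssim\rho_i$ or $\lesssim\rho_j$. So the term is $\lesssim\Theta^k$ times a product of \emph{units}, and possibly of spare factors $1/\Theta\le x$. The units are of four kinds:
\[
\|\R_{ij}\|,\qquad\Theta^{1-p}\|\R^{(p)}_{ij}\|\ \ (p\geq2),\qquad\rho_i\rho_j,\qquad(\rho_i+\rho_j)/\Theta.
\]
On acceptable pairs every unit is $\lesssim1$; the second kind is $\lesssim(\rho_i\rho_j)^{1/2}$. The first kind has $L^2$ norm $\lesssim m^{-1/2}$. The other kinds have $L^2$ norm $\lesssim xm^{-1/2}$, by $\|\R^{(p)}\|_2\lesssim\Theta^p$ and (H4).

Since $\sum(p-1)+s=k>0$, every term contains a spare factor or a unit that is not of the first kind. This proves the variance bound. It also shows that terms with at least two units have expectation $\lesssim x\Theta^k/m$. The same bound holds for the errors in \eqref{pivot} and in $\G^{-1}=1+O(1/m)$.

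In the terms with one unit we may let $i,j$ be independent and uniform. Indeed the rejection probability is $\lesssim1/m$, so this costs $\lesssim x\Theta^k/m$ by Cauchy--Schwarz. There are three types of such terms:
\begin{itemize}
\item $\tr(J\R^{(k+1)}_{ij})$, which has mean zero because row sums vanish;
\item $-\tr\R^{(k)}_{ii}$ with a weight inserted, and the same at $j$, which give $-2k\mm_k/m$ in total;
\item $\tr(J\R^{(p)}_{ii}J\R^{(p')}_{jj})$ with $p+p'=k+2$, which has mean $\tr(J\langle\R^{(p)}\rangle J\langle\R^{(p')}\rangle)$.
\end{itemize}
In the last type, the terms with $p=2$ or $p'=2$ give the stated formulas. If $p=1$ and $k\geq2$, then (H1) and (H3) give the bound $(\Theta/m)\Theta^km^{-1/2}\le x\Theta^k/m$. There remains only $p=p'=3$, for $k=4$.
\end{proof}

\subsection{Diagonal blocks and the resolvent}

Put $d_X=\sum_k\tr(X\R_{kk}^2)$ and $p_X=\Tr(\Psi^*X\Psi)$.

\begin{lem}\label{diag}
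For $0\le X\lesssim1$,
\[
\E d_X'\le d_X+\tfrac2m\,d_{\M_mX-X}+n^{-c}d_*/m,\qquad
\E p_X'\le p_X+\tfrac2m\,p_{\M_mX}+n^{-c}\|\Psi\|_2^2/m.
\]
\end{lem}

\begin{proof}
Removing $i$ and $j$ changes $d_X$ by $-\frac2md_X$ in expectation, up to the allowed error. The projection $Q$ changes the other diagonal blocks by $\lesssim1/m$ in $L^2(\ell^2)$, and so contributes $\lesssim\sqrt{d_*}/m$. It remains to add $\delta_k=(\R\iota H\iota^*\R)_{kk}$ to $\R_{kk}$.

By Lemma \ref{meanH}, the linear term is
\[
\lesssim m^{-3/2}\sum r_kb_k\lesssim(d_*\av b^2)^{1/2}/m\le n^{-c}d_*/m.
\]
Including $k=i,j$ in this sum costs only $\av r_i^2e_{ij}$.

For the quadratic term, split $\delta_k$ according to the four entries of $H$. We have $\av\sum_k\|\R_{ki}\|^2\|\R_{kj}\|^2\lesssim\av b^2/m$. This handles the squares of the off-diagonal parts. Since $r_ir_j\le1$, it also handles the product of the two diagonal parts.

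Since $1+\R\geq0$, we have $\|\R_{ki}\|^2\le(1+r_k)(1+r_i)$. Therefore
\[
\sum_k\tr\bigl(X(\R_{ki}H_{ii}\R_{ik})^2\bigr)\le\sum_k(1+r_k)(1+r_i)\tr\bigl(\R_{ik}X\R_{ki}H_{ii}^2\bigr).
\]
Drop the factors $(1+r_k)(1+r_i)$, and replace $H_{ii}$ by $J\R_{jj}J$. The mean is then $d_{\M_mX}/m$. By Lemma \ref{rows}, the two errors are $\lesssim d_*/m$ times, respectively,
\[
(1+\max r)\,\av(rb)\lesssim\Theta^{-0.1}\qquad\text{and}\qquad\max_j\av_i(b_ie_{ij})\lesssim\Theta^{-0.05}.
\]
The part with $H_{jj}$ is the same. The remaining cross terms are small by Cauchy--Schwarz.

For the second claim, drop $Q$ and let $v$ be a column of $\Psi$. The linear term is $\lesssim\Theta m^{-3/2}\|v\|^2\le x\|v\|^2/m$. The increment of $v$ is $\R_{\cdot j}Jv_i+\R_{\cdot i}Jv_j$ plus an error. The two squares give the main term, and their product contributes $\lesssim\Theta^2\|v\|^2/m^2$. By \eqref{pivot}, the mean square of the error is $\lesssim\|v\|^2/m$ times
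\[
\max_i\av_j(b_je_{ij}^2+b_ir_j^2)\lesssim\Theta^{-0.05}.\qedhere
\]
\end{proof}

\section{The critical stage}\label{s6}

Let $m_1$ be the even integer nearest to $n^{2/3}N^{1/3}$. Put
\[
\Theta^4=N^{0.03}n^2/m_1,\qquad x=\Theta/\sqrt{m_1}\asymp N^{-0.2425},\qquad d_*=\Theta^{0.58}.
\]
We choose uniform acceptable pairs until $m=m_1$. Multilinear forms are given their Euclidean norms.

\begin{prop}\label{crit}
A.a.s., for all $m\geq m_1$,
\begin{gather*}
\|\mm_1\|\le\Theta,\qquad m\|\M_m-\bar\M_\tau\|_2\le N^{0.01}x\Theta^2,\qquad\|\mm_3\|\le N^{0.01}n,\\
\Tr\R^4\le\Theta^4,\qquad d\le d_*,\qquad\|\Psi\|_2\le n^2.
\end{gather*}
\end{prop}

\begin{proof}
These bounds hold initially with room to spare, and they imply (H1)--(H3). We check (H4). As $\R\geq-1$, we have $\Tr|\R|^3\lesssim N^{0.01}n$. Split $\R^2$ at the eigenvalue $y\geq1$. This gives $b_k\le y(2+r_k)+b_k''$, where $b''_k\le b_k$ and $\av b''\lesssim N^{0.01}n/(my)$. With the first bound in Lemma \ref{rows}, and the best $y$, we get
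\[
\av b^2\lesssim N^{0.005}\Theta^{0.28}(n/m)^{1/2}+\Theta^2d_*/m.
\]
Since $\Theta^{1.72}\geq n^{0.57}$, this implies (H4).

In Lemmas \ref{mom} and \ref{diag} we may replace $\M_m$ by $\bar\M_\tau$, since their difference is at most $N^{0.01}x^3$. By Lemma \ref{contr}, the linear parts of the recursions for $\mm_1$, $\mm_3$ and $m(\M_m-\bar\M_\tau)$ are then contractions. For the last of these, the remaining quadratic term is $O(N^{0.02}x^4\Theta^2/m)$. Summing the errors and variances over $m$ and using \eqref{hilb}, we find fluctuations $\lesssim x\Theta$, $\lesssim n$ and $\lesssim x\Theta^2$ respectively. Here we used $\Theta^3\le n$. These are polynomially smaller than the thresholds.

For the other three bounds, define weights backwards in time by $X_{m_1}=1$ and
\[
X_m=X_{m-2}+\tfrac2m(\bar\M_\tau X_{m-2}-X_{m-2})+\tfrac2m.
\]
The map $\bar\M_\tau$ preserves positivity and is a contraction. Hence $1\le X_m\lesssim1$.

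Consider $\Tr(X_m\R)^4\geq\Tr\R^4$. Since $\R X\R X\R X\R\geq0$, the change of weight absorbs the linear term of Lemma \ref{mom}. So this quantity has rate $0$, and its sources sum to
\[
\lesssim x\Theta^4+N^{0.02}n^2/m_1\lesssim N^{-0.01}\Theta^4.
\]
In the same way, $d_{X_m}$ has rate $0$ and source $n^{-c}d_*/m$, while $p_{X_m}$ has rate $1+o(1)$.
\end{proof}

At time $m_1$ we have $m\tau^2\asymp N$. Let $s=\tau S^0$ in the finite model, and let $s_+$ be its positive part. Put $P_\pm=\frac12(1\pm J)$. Define positive semidefinite $m\times m$ matrices by $g^\pm_{kl}=\tr(P_\pm(s_+)_{kl})$.

\begin{prop}\label{struct}
At time $m_1$ the following hold.
\begin{itemize}
\item[(a)] $\Tr s^2\lesssim N$ and $\Tr s^4\lesssim N^{1.03}$.
\item[(b)] $\|S^\nu\|_2^2\lesssim m(\tau/\nu+N^{-0.7})$ for $\nu\geq\tau$.
\item[(c)] $\Tr\min(|s|,y)^2\lesssim N\sqrt y+N^{0.3}$ for $N^{-2}\le y\le1$.
\item[(d)] $\Tr(g^+g^-)\lesssim N^{0.3}$.
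\end{itemize}
\end{prop}

\begin{proof}
Part (a) is (H1). The matrix $S^\nu$ is a fixed linear function of $\R$. Applied to the term of $\bar\M_\tau$ indexed by $\gamma$, this function keeps the words with both letters and kills the others. So the map $X\mapsto J\langle SXS\rangle J$ is within $N^{-0.7}$ of $\mathcal S$. Lemma \ref{gauss} gives (b).

For (c), choose $\nu\asymp\tau/\sqrt y$ and let $\Delta=\Pi(G^0-G^\nu)\Pi\geq0$. By \eqref{Dnu} and (H3), $\Tr\Delta\lesssim m\nu$. By \eqref{Dnu} and (b),
\[
\|S^0-\Delta\|_2^2\lesssim m(\sqrt y+N^{-0.7}).
\]
Now use $\Tr\min(\tau\Delta,y)^2\le y\tau\Tr\Delta$ and the Hoffman--Wielandt inequality.

For (d), write $[a,b]=\sum_{kl}\tr(P_+a_{kl})\tr(P_-b_{lk})$. Then $-2[S,S]/m$ is the trace of $X\mapsto J\langle SXS\rangle J$ on the eigenspace $\J=-1$. By Lemma \ref{gauss}, $|[s,s]|\lesssim N^{0.3}$.

It remains to bound $[s_+,s_-]$ and $[s_-,s_+]$, where $s_-=s_+-s$. We have $\|s_-\|\le5\tau$, because $\R\geq-1$ and $\|C\|\le4$. The part of $s_+$ above $N^{-2}$ has trace $\lesssim N^3$, so it contributes $\lesssim N^3\tau$. The rest contributes $\lesssim N^{0.3}$, by (c) and Cauchy--Schwarz.
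\end{proof}

\section{Damping}\label{s7}

In this section $\Theta$ and $x$ are unchanged, and $\tau$ denotes its value at time $m_1$. Note that $\sqrt m$, $1/\tau$ and $n^{1/3}$ all agree with $\Theta$ up to factors $N^{O(1)}$.

\subsection{Choice of the bias}

Let $y=N^{-0.02}$. Let $U^\pm$ be the spectral projection of $g^\pm$ above $y$; it has rank $\lesssim N/y^2$. We choose a subprojection $W^\pm\le U^\pm$ whose range has two properties.
\begin{itemize}
\item The form $g^\mp$ is at most $y^2$ on it.
\item It is orthogonal to every $\mathbb R^m$-component of every eigenvector of $s$ with eigenvalue above $N^{0.1}$.
\end{itemize}
By Proposition \ref{struct}(a,d), we can arrange that $U^\pm-W^\pm$ has rank $\lesssim N^{0.3}y^{-3}+N^{0.63}\lesssim N^{0.63}$. Put
\[
\mathbf W_1=P_+\otimes W^++P_-\otimes W^-,\qquad\mathbf W_2=P_-\otimes W^++P_+\otimes W^-.
\]
Then $J\otimes(W^--W^+)=\mathbf W_2-\mathbf W_1$. Define $Z_a=y^{-1}s_+^{1/2}\mathbf W_as_+^{1/2}$ and $Z=Z_2-Z_1$, and
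\[
s_\theta=s_+^{1/2}(1-\theta Z)^{-1}s_+^{1/2}\qquad(0\le\theta\le1).
\]

\begin{lem}\label{alg}
We have $\|Z_2\|\le\frac12$, so $s_\theta$ is defined and $s_\theta\le2s_+$. Moreover $\|s_1\|_2^2\lesssim N^{0.99}$, and $s_1\le s_++Y$ for some $Y\geq0$ with $\Tr Y\lesssim N^{0.44}$.
\end{lem}

\begin{proof}
A positive block matrix is at most the block size times its partial trace. So the first property of $W^\pm$ gives $\|Z_2\|\lesssim y$. Hence $(1-Z)^{-1}\le1+2Z_2$, and we take $Y=2s_+^{1/2}Z_2s_+^{1/2}$. By the second property and Proposition \ref{struct}(d),
\[
\Tr Y\le2N^{0.1}\Tr Z_2\le4N^{0.1}y^{-2}\Tr(g^+g^-)\lesssim N^{0.44}.
\]

Let $\mathbf U=P_+\otimes U^++P_-\otimes U^-$. Then $\|s_+^{1/2}(1-\mathbf U)s_+^{1/2}\|\lesssim y$. So, up to an operator of rank $\lesssim N^{0.63}$, we have $s_+\le n^{o(1)}y(1+Z_1)$. Since $1-Z\geq\frac12(1+Z_1)$, all but $\lesssim N^{0.63}$ eigenvalues of $s_1$ are $\lesssim y$. Using $s_1\le2s_+$ and Proposition \ref{struct}(a,c), we get
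\[
\|s_1\|_2^2\lesssim N\sqrt y+(N^{0.63}N^{1.03})^{1/2}\lesssim N^{0.99}.\qedhere
\]
\end{proof}

We need a bias with small entries. We have $U^\pm_{kk}\le y^{-2}((g^\pm)^2)_{kk}\lesssim y^{-2}\tau^2(1+b_k)$. Since $\av b^2\le\Theta^{0.58}$, the sides with $b_k>\Theta^{0.62}$ contribute at most $N^{O(1)}\Theta^{-0.04}$ to $\Tr U^\pm$. Set the rows and columns of these sides to zero in $\tau y^{-1}(W^--W^+)$, and compress to $\F$. Call the result $f$, and put $F=J\otimes f$. Then $f$ has rank $N^{O(1)}$, and
\[
|f_{ij}|\le N^{O(1)}\Theta^{-2.38},\qquad\|f/\tau-y^{-1}(W^--W^+)\|\le N^{O(1)}\Theta^{-0.02}.
\]

Let $\R_1$ be the value of $\R$ at time $m_1$. Define
\[
\Phi_\theta=(1-\theta\R_1F)^{-1},\qquad\bar\R_\theta=\Phi_\theta\R_1.
\]
These satisfy $\partial_\theta\bar\R=\bar\R F\bar\R$ and $\partial_\theta\Phi=\bar\R F\Phi$.

In the summand $\nu=0$ we have $\tau\R_1=s_++O(\tau)$. By Lemma \ref{alg} and the resolvent identity, $\|\Phi_\theta^{\pm1}\|\le N^{O(1)}$, and
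\begin{equation}\label{target}
\bar\R_\theta-\R_1=(s_\theta-s_+)/\tau+O(\Theta^{0.99})\quad\text{in trace norm.}
\end{equation}
The other summands of $\R_1$ have norm $\lesssim n^{0.3}$, by Lemma \ref{mono}. In them $\Phi_\theta=1+o(1)$, and $\bar\R_\theta-\R_1$ has trace norm at most $\Theta^{0.9}$.

\subsection{Realizing the bias}

We perform $\ell=\lfloor\Theta^{1.64}\rfloor$ steps, ending at $m_2=m_1-2\ell$. Let $f^t$ be the compression of $f$ to the space $\F$ after $t$ steps. Give the ordered pair $(i,j)$ the probability $m^{-2}+f^t_{ij}/(2\ell)$, and condition on acceptability. The density relative to uniform choice, before conditioning, is $1+O(\Theta^{-0.01})$. So these steps are nearly uniform. Put $\theta=t/\ell$, extend $\R$ by zero to the glued sides, and let $E=\R-\bar\R_\theta$.

\begin{prop}\label{push}
A.a.s., throughout this stage,
\[
\|E\|_2\le\Theta^{0.95},\qquad\Bigl\|\sum_kE_{kk}\Bigr\|\le\Theta^{0.96},\qquad d\le\Theta^{0.59},\qquad\|\Psi\|_2\le n^3.
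\]
\end{prop}

\begin{proof}
These bounds give (H1) and (H2) with $d_*=\Theta^{0.59}$. Lemma \ref{rows} then gives (H4). Every estimate in \S\ref{s5} that was made in absolute value still holds. In Lemma \ref{meanH}, the bias contributes $J\otimes f^t/\ell$, and we bound the diagonal blocks simply by $\av r/m$. Thus
\begin{equation}\label{H0}
\mathbf H=J\otimes f^t/\ell+\mathbf H_0,\qquad\ell\|\mathbf H_0\|\lesssim\ell\,\Theta^{0.3}m^{-3/2}\le N^{O(1)}\Theta^{-1.06}.
\end{equation}

\emph{The first two bounds.} Let $\tilde\R=\R+\R\iota H\iota^*\R$. Then $\tilde\R\iota=\R\iota H\G\Sigma_2$. With \eqref{pivot} this shows that $Q\tilde\R Q-\tilde\R$ has mean $\lesssim m^{-1/2}$ in $\|\cdot\|_2$. The sum of its diagonal blocks has mean $\lesssim\Theta^{0.3}m^{-1/2}$. Both $\R'-\R$ and the sum of its diagonal blocks have second moment $\lesssim1$.

So $\E(\R'-\R)=\R F\R/\ell$, up to errors whose total over the stage is at most $N^{O(1)}\Theta^{0.94}$. This holds both in $\|\cdot\|_2$ and for the sum of the diagonal blocks. The total variance is $\lesssim\ell$. Now
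\[
\R F\R-\bar\R F\bar\R=\bar\R FE+EF\bar\R+EFE.
\]
The first two terms on the right cancel in the evolution of $\Phi_\theta^{-1}E(\Phi_\theta^*)^{-1}$. The last has $\|\cdot\|_2$ at most $N^{O(1)}\Theta^{0.9}$. Hence \eqref{hilb} bounds $E$ at the scale $N^{O(1)}\Theta^{0.94}$. The whole right side has trace norm at most $N^{O(1)}\Theta^{0.95}$, which gives the second bound.

\emph{The bound on $\Psi$.} In the same way, $\E(\Psi'-\Psi)=\bar\R F\Psi/\ell+O(\Theta^{-0.01}/\ell)\Psi$. The proof of Lemma \ref{diag} gives $\E\|\Psi'-\Psi\|_2^2\lesssim\|\Psi\|_2^2/m$. So $\|\Phi_\theta^{-1}\Psi\|_2^2$ grows by a bounded factor in expectation.

\emph{The bound on $d$.} Follow the proof of Lemma \ref{diag} with $X=1$. By \eqref{H0}, all terms add up to $O(\Theta^{0.58})$ over the stage, except for
\begin{equation}\label{drift}
\frac2\ell\sum_k\|\R_{kk}\|_2\,\|(\R F\R)_{kk}\|_2.
\end{equation}
In the summand $\nu=0$ write $\R=\Delta+R_*$, with $\Delta=\Pi(G^0-G^{\nu_0})\Pi\geq0$. In the other summands put $\Delta=0$ and $R_*=\R$. Then $\|R_*\|\lesssim n^{0.3}$. The proof of Lemma \ref{rows} shows that $b_k^*=\|(R_*^2)_{kk}\|$ satisfies $\av(b^*)^2\lesssim\Theta^{0.56}$.

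Let $F_*=\tau\bigl(y^{-1}(\mathbf W_1+\mathbf W_2)+\Theta^{-0.01}\bigr)$, so that $\pm F\le F_*$ in the summand $\nu=0$. By \eqref{target}, $\tau\Delta=s_\theta+O(\Theta^{-0.005})$ in norm. Since $1-\theta Z\geq\frac12+\theta Z_1$ and $\|Z_1\|\le N$,
\[
\kappa:=\|F_*^{1/2}\Delta F_*^{1/2}\|\le\Bigl\|\frac{Z_1+1/2}{\theta Z_1+1/2}\Bigr\|+o(1)\le\frac{O(1)}{\theta+1/N},
\]
with an absolute constant. Also $\pm\R F\R\le2\kappa\Delta+2R_*F_*R_*$. In \eqref{drift}, the terms with $R_*$, in all summands, contribute at most
\[
N^{O(1)}\ell^{-1}(d_*\Theta^{0.56})^{1/2}\le\Theta^{0.58}/\ell.
\]

Next, $\|\Delta_{kk}\|_2\le O(1)\|\R_{kk}\|_2+n^{o(1)}\nu_0$. The sides at which the first term dominates contribute $O(\kappa d/\ell)$. At the other sides we use $\|\R_{kk}\|_2\lesssim\nu_0$ and $\|(\R F\R)_{kk}\|\le\|F\|b_k$. Together they contribute $\lesssim\nu_0m\|F\|/\ell\le\Theta^{0.58}/\ell$.

Since $\int_0^1\kappa\,d\theta=O(\log N)$, the expectation of $d$ stays below $N^{O(1)}\Theta^{0.58}$.
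\end{proof}

At time $m_2$ let $a=\sum_kS^0_{kk}$ in the true model. By Proposition \ref{push}, \eqref{target} and Lemma \ref{alg}, its positive part is $\lesssim N^{0.44}/\tau$. Its negative part $a_-$ is tame and has norm at most $N^{O(1)}\Theta$.

We now \emph{add} $a_-/(m-1)\otimes1_\F$ to $R^0$, and its compression to the finite model. This can only make admissibility harder to achieve. It cancels $a_-$, and it changes $\|S\|_2$ and $\sqrt d$ by at most $N^{O(1)}$. Using also Proposition \ref{struct}(b), we have for every remaining $\nu$
\begin{equation}\label{start}
\|S^\nu\|_2^2\lesssim N^{-0.01}m,\qquad\Bigl\|\sum_kS^\nu_{kk}\Bigr\|\lesssim N^{-0.06}\sqrt m,\qquad d\le2\Theta^{0.59}.
\end{equation}

\section{The subcritical stage}\label{s8}

Let $\beta=N^{-0.001}$, and define $\delta$ by $m_2^{-\delta}=\beta^3$. The parameters now vary with time:
\[
\Theta=m^{1/2-\delta},\qquad x=m^{-\delta},\qquad d_*=\Theta^{0.6}.
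\]
We choose uniform acceptable pairs until $m=m_3$, the least even integer above $1/\beta$. We argue for each $\nu$ separately, with $S$ and $C$ in the true model.

\subsection{Weights}

Propagation along a chain does not shrink the frequencies $\eta\ll\tau$. We compensate with weights. Put $\eta_m=\Lambda^5\tau$, $B_0=\exp(\log^{0.9}n)$ and $\alpha=1-\log^{-0.1}n$. Let
\[
\psi(\eta)=\Lambda\min(\eta_m/\eta,B_0)^\alpha\,1_{\eta\le\eta_m},\qquad V_0=1,\quad V_+=\psi^{1/2},\quad V_-=V_+J.
\]
Put $\Omega=\sum_aV_a^*V_a$, so that $1\le\Omega\lesssim1$. For an operator $Y$ write $Y^{ab}=V_aYV_b^*$, and
\[
\|Y\|_\Omega^2=\sum_{a,b}\|Y^{ab}\|_2^2,\qquad|Y|=\sum_{a,b}\|Y^{ab}\|_2.
\]
We use two facts.

\smallskip
\noindent(T) For every $v$ and every $w\geq1$,
\[
\|V_+L^wv\|\le\|V_+v\|,\quad\|V_-L^wv\|\le n^{-c}\|v\|,\quad\|L^wv\|\le\Lambda^{-1/2}\|V_+v\|+e^{-w\eta_m}\|v\|.
\]
The middle bound holds because the kernel of $J$ is bounded and $\int\psi\lesssim\tau$. By \eqref{len}, $\av e^{-w\eta_m}=o(1)$. So, up to relative errors of mean $o(1)$, the operator $L^w$ preserves only the component $V_+v$, and does not increase it. The same holds for $M^w$ and $V_-$.

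\smallskip
\noindent(W) For tame $v$, replacing $m$ by $m-2$ gives
\[
\|V'_\pm v\|\le(1-\alpha/m)\|V_\pm v\|+o(1/m)\|v\|+\text{negligible}.
\]
This is clear for $\eta>\eta_m/B_0$. By \eqref{nik}, the integral of $\psi|v|^2$ over $\eta\le\eta_m/B_0$ is at most $\Lambda^8B_0^{\alpha-1}\|v\|^2=o(\|v\|^2)$, up to a negligible error.

\smallskip
Let $\Omega_j=L^{w}\Omega L^{w}+M^{w'}\Omega M^{w'}$, where $w=w_{j^-}$ and $w'=w_j$. By (T), $\Omega_j\le(1+o(1))(\Omega-1)+\epsilon_j$, with scalars $0\le\epsilon_j\le3$ and $\av\epsilon_j=o(1)$. Together with (W), this gives, as forms on tame vectors,
\begin{equation}\label{key}
(\Omega'-\Omega)+\tfrac2m(\av\Omega_j-\Omega)\le-\tfrac2m(1-o(1))\Omega,
\end{equation}
up to a negligible error.

\subsection{Decay}

Define
\[
P=\|S\|_\Omega^2,\qquad\mathsf n=\av\bigl(\Lambda|S_{kk}|+|S_{kk^+}|\bigr),\qquad a=\sum_k\R^\nu_{kk}.
\]

\begin{prop}\label{sub}
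A.a.s., for all $m_3\le m\le m_2$ and all remaining $\nu$,
\[
P\le\beta^{9.6}m,\qquad\mathsf n\le\beta^{4.9},\qquad\|a\|_\Omega\le\Theta,\qquad d\le d_*,\qquad\|\Psi\|_2\le n^{20}.
\]
\end{prop}

\begin{proof}
By \eqref{start}, these hold initially with polynomial room; in particular $P\lesssim\beta^{10}m$ and $\mathsf n\lesssim\beta^5$. They imply (H1)--(H3), and Lemma \ref{rows} gives (H4).

\emph{The last three bounds.} In $\langle\R X\R\rangle$ we may replace the summand $\R^\nu$ by $C$, with an error $\lesssim\beta\|X\|$. In particular $\M_m(1)\le17$, and Lemma \ref{diag} gives the bound on $\Psi$.

By \eqref{cent}, the blocks $\R^\nu_{kk}$ are tame up to errors $\lesssim1/m$, and the doubles contribute $\lesssim1/m$ to $d$. On tame vectors, $\M_m(\Pi\Omega\Pi)$ agrees with $\av\Omega_j$ up to $n^{-c}$. Lemma \ref{diag} and \eqref{key} show that $d_\Omega$ has rate $-1+o(1)$ and source $n^{-c}d_*/m$. The threshold $d_*$ decays more slowly than $m^{0.3}$, so it is not reached.

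By Lemma \ref{mom}, up to an error $n^{-c}\Theta/m$,
\[
\E a'=a+\tfrac2m\bigl(\av(L^waL^w+M^waM^w)-a\bigr).
\]
By (T), the average feeds only the components $a^{++}$ and $a^{--}$, each with coefficient at most $1$. By (W), the weights remove these contributions. So $\|a\|_\Omega^2$ has rate $-2+o(1)$ and source $n^{-c}\Theta^2/m$. This suffices, since $\Theta^2$ decays more slowly than $m$.

\emph{The recursion for $S$.} Put $H_C=(\G\Sigma_2-\iota^*C\iota)^{-1}$. By \eqref{cent}, $\|H_C-\Sigma_2\|\lesssim1/m$. From \eqref{step} and $H^{-1}=H_C^{-1}-\iota^*S\iota$ we obtain
\begin{equation}\label{rec}
S'=\Gamma(S+Y)\Gamma^*+E_0,\qquad\Gamma=Q(1+C\iota H_C\iota^*),\qquad Y=S\iota H\iota^*S,
\end{equation}
where $E_0=Q(C+C\iota H_C\iota^*C)Q-C'$.

The map $\Gamma$ deletes the coordinates $i$ and $j$ of a vector $v$. It adds $L^wv_i$ to the coordinate $j^-$ and $M^{w'}v_i$ to the coordinate $j^+$. It does the same with $i$ and $j$ exchanged. Beyond this it changes each coordinate by $\lesssim(\|v_i\|+\|v_j\|)/m$.

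Each term of $E_0$ contains a factor $\cc_{ab}J\cc_{a'b'}$. The Hilbert--Schmidt norm of this factor is at most the product of the $L^2(d\eta)$ norms of the two entries. Let $h_k=1$ at the four neighbours of $i$ and $j$, and $h_k=1/m$ elsewhere. By \eqref{cent} and Lemma \ref{chains}, there are numbers $\xi_k$ with
\begin{equation}\label{E0}
\|(E_0)_{kl}\|_2\lesssim\xi_kh_l,\qquad\E\sum_k\xi_k^2\lesssim\av(1/w)+1/(mw_{\min})\le n^{-1/4}.
\end{equation}

Let $\hat b_i=\sum_k\|S_{ki}\|_2^2$. By \eqref{pivot} and Lemma \ref{rows},
\begin{equation}\label{Y}
\|Y\|_2\lesssim(\hat b_i\hat b_j)^{1/2}+\hat b_ir_j+\hat b_jr_i,\qquad\E\|Y\|_2\lesssim P/m,\qquad\E\|Y\|_2^2\le n^{-c}P/m.
\end{equation}
The same bounds hold for the sum of the norms of the blocks $Y_{kk}$ and $Y_{kk^+}$. Call a block of $S$ \emph{crossed} if one index is within two steps of $i$ and the other is within two steps of $j$. A crossed block has $L^2$ norm $\lesssim\sqrt P/m$.

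\emph{The bound on $\mathsf n$.} In $m\mathsf n$, the crossed blocks, the $1/m$ corrections, $Y$ and $E_0$ give a source
\[
\lesssim\sqrt P/m+P/m+n^{-1/8}\lesssim\beta^{5.3}.
\]
The remaining terms are as follows.

A block $S_{kk}$ is deleted at rate $1$. It then reappears as $L^wS_{kk}L^w$ and $M^{w'}S_{kk}M^{w'}$ on the diagonal. As for $a$, (T) and (W) give the net rate $-1+o(1)$.

A block $S_{kk^+}$ is deleted at rate $2$. It reappears at rate $1$ as $L^wS_{kk^+}$, and at rate $1$ as $S_{kk^+}M^{w'}$. So its $(a,b)$ component has rate
\[
-2+1_{a=+}+1_{b=-}-\tfrac12(1_{a\neq0}+1_{b\neq0})\le-1,
\]
up to errors $o(1)|S_{kk^+}|$.

Finally, if $j$ lies on a boundary component with three sides, then $S_{ii}$ also feeds the adjacent block $(j^+,j^-)$. The factor $\Lambda$ in $\mathsf n$ makes this a relative error $o(1)$.

Hence $m\mathsf n$ has rate $-1+o(1)$, and $\mathsf n$ has expectation $\lesssim\beta^5$.

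\emph{The bound on $P$.} Let $\mu=\Gamma^*\Omega\Gamma-\Omega$, so that
\[
\|\Gamma(S+Y)\Gamma^*\|_\Omega^2=\Tr\bigl((\Omega+\mu)(S+Y)\bigr)^2.
\]
As a form on zero-sum vectors, up to corrections $\lesssim1/m$ in the rows and columns $i,j$,
\[
\langle v,\mu v\rangle=\langle v_i,(\Omega_j-\Omega)v_i\rangle+2\langle v_i,J(C\Omega v)_j\rangle+(i\leftrightarrow j).
\]
The vector $C\Omega v$ has zero sum. So $\E\mu=\frac2m(\av\Omega_j-\Omega)+O(n^{-c}/m)$. Also $\E\|\mu S\|_2^2\lesssim P/m$.

The proof of Lemma \ref{meanH} applies equally to the true pivot. It gives
\[
|\E\Tr(\Omega S\Omega Y)|\lesssim m^{-3/2}\|S\|P\le\beta P/m.
\]
The other terms containing $Y$ are at most $n^{-c}P/m$, by \eqref{Y} and Cauchy--Schwarz. By \eqref{E0}, the terms containing $E_0$ are $\lesssim n^{-1/8}(P/m)^{1/2}+n^{-1/4}$.

It remains to consider $2\Tr(\mu S\Omega S)+\Tr(\mu S\mu S)$. Expand the second trace using the description of $\Gamma$. Terms with a crossed block or a $1/m$ correction have expectation $\lesssim m^{-1/2}P/m$. The terms
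\[
S_{ii}\cdot S_{j^\pm j^\pm}\qquad\text{and}\qquad S_{ii^\pm}\cdot S_{jj^\pm},
\]
with all choices of signs and with $i,j$ possibly exchanged, have expectation $\lesssim\mathsf n(P/m)^{1/2}$.

The only other terms are $\tr(\mu_{ii}S_{ii})^2$ and the same at $j$. For all but a fraction $o(1)$ of the sides $j$ we have $-\Omega\le\mu_{ii}\le o(1)\Omega$, and always $\mu_{ii}\le3\Omega$. Since $S_{ii}\Omega S_{ii}\le(S\Omega S)_{ii}$, it follows that
\[
\E\bigl[\tr(\mu_{ii}S_{ii})^2+\tr(\mu_{ii}(S\Omega S)_{ii})\bigr]\le o(1)P/m.
\]
So these terms use up at most one of the two copies of $\Tr(\mu S\Omega S)$.

Apply \eqref{key} to the other copy. We find that $P$ has rate $-1+o(1)$ and source $\lesssim\beta^{9.7}$. Hence $P/m$ has expectation $\lesssim\beta^{9.7}$, which is polynomially below its threshold.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $n=12g-6$ be large. By Lemma \ref{chains} and Propositions \ref{crit}, \ref{push} and \ref{sub}, with positive probability we reach $m=m_3\asymp1/\beta$ by admissible gluings. At that time, for $\nu=0$,
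\[
\|S\|=O(m^{-4.3}),\qquad w_{\min}\geq n^{0.9}.
\]

We first complete the matching. Every boundary component has at least three sides. Gluing sides of two different components merges them and closes no cusp, so we can reduce to a single component. Now glue opposite sides of that component. The result is a connected surface $X$ with one or two cusps. If it has genus $g'$ and $k$ cusps, then $k-n/2+n/3=2-2g'$. Since $n/6=2g-1$ is odd, $k=1$ and $g'=g$. The surface is tiled by copies of the Farey triangle, so $X=\Gamma_g\backslash\mathbb H$ for a torsion-free subgroup $\Gamma_g$ of index $n$ in $\mathrm{PSL}_2(\mathbb Z)$.

Let $\sigma$ be this matching of the last $m$ sides. We show that $\Sigma=J\otimes\sigma$ is admissible on $K\otimes\F$. As there is one cusp, $\cc_0(\eta)\sigma$ is a weighted $m$-cycle, with weights $c_k\in(0,1)$. Numbering the sides along the cycle, we have for $v\in\mathbb R^m$
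\[
\langle v,(1-\cc_0\sigma)v\rangle=\tfrac12\sum_k\bigl[(1-c_k)(v_k^2+v_{k+1}^2)+c_k(v_k-v_{k+1})^2\bigr]\geq\tfrac14\sum_k(v_k-v_{k+1})^2.
\]
The operator $1-\cc\sigma$ on $\F$ is the Schur complement of $1-\cc_0\sigma$ with respect to the constants. So its symmetric part is at least $4m^{-2}$.

Put $\A_1=\cc\sigma$ and $\B_1=J\cc^*J\sigma$. It follows that $1-\theta\A_1$ and $1-\theta\B_1$ have inverses of norm at most $m^2$, for all $\theta\in[0,1]$. By \eqref{cent}, $\|\A_1\B_1\|\lesssim m^{O(1)}/w_{\min}\le n^{-1/2}$. Therefore
\[
(\Sigma-\theta R)\Sigma=(1-\theta\A_1)(1-\theta\B_1)-\theta^2\A_1\B_1-\theta S\Sigma
\]
is invertible for all $\theta\in[0,1]$. By Lemma \ref{schur} the last gluing is admissible.

The term added at time $m_2$ was nonnegative. So the complete gluing is admissible for $T$ itself, at $\nu=0$. Let $f\in C_c^\infty(X)$ be orthogonal to all lifts from the modular surface. Its traces sum to zero over the $n$ sides and satisfy the gluing conditions. By \eqref{energy},
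\[
q_0(f)\geq\mathcal E_T(u)-\|u\|^2\geq0.
\]
Thus $X$ has no new spectrum below $\frac14$. The modular surface itself has no spectrum in $(0,\frac14)$ \cite[Ch.~11]{Iwa}. This proves the theorem.\qed

\section{Proof of Corollary \ref{closed}}

Let $X=X_g$, and let $\bar X$ be the closed Riemann surface of genus $g$ obtained by filling in the cusp. Give $\bar X$ its hyperbolic metric. The inclusion $X\to\bar X$ is holomorphic and is not a covering. By the Schwarz--Pick lemma, the area forms satisfy $dA_{\bar X}<dA_X$ everywhere on $X$.

Let $\varphi$ be an eigenfunction for $\lambda_1(\bar X)$. It is bounded, and its Dirichlet energy is conformally invariant, so its restriction lies in $H^1(X)$. Let $\bar\varphi$ be its mean with respect to $dA_X$. By Theorem \ref{main},
\[
\int|\nabla\varphi|^2\geq\frac14\int(\varphi-\bar\varphi)^2dA_X>\frac14\int(\varphi-\bar\varphi)^2dA_{\bar X}\geq\frac14\int\varphi^2\,dA_{\bar X}.
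\]
Hence $\lambda_1(\bar X)>\frac14$.\qed

\end{document}
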